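\documentclass[11pt]{article}
\usepackage{fullpage,algorithm,amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{hyperref}
\declaretheorem[parent=section]{theorem}
\declaretheorem[sibling=theorem]{definition}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{fact}
\DeclareMathOperator{\E}{\mathbb{E}}
\let\epsilon=\varepsilon
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cF}{\mathcal{F}}

\title{Estimating High-Dimensional Earth Mover's Distance\\ via Hashing and Local Rerouting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob each hold $n$ points in a high-dimensional $\ell_1$ or $\ell_2$ space and want to estimate the earth mover's distance between their sets. The best published approximation with sublinear communication is $\tilde O(\log n)$. We improve this exponentially. For every constant $\delta>0$ we obtain an $O(\log\log n)$ approximation from $O(n^\delta)$ bits, and we obtain an $O((\log\log n)^3)$ approximation from $n^{o(1)}$ bits. On the Hamming cube $\{0,1\}^d$ we obtain an $O(c)$ approximation from $2^{O(d\log c/c)}\polylog(n)$ bits. For $d=O(\log n)$ this is a constant factor from $O(n^\delta)$ bits.

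Our protocols are interactive. Their main component repeatedly improves a transport plan that neither party ever writes down. Locality sensitive hashing reduces the general problem to this component, in such a way that each matched pair of points is charged at only $O(\log\log n)$ distance scales.
\end{abstract}

\section{Introduction}

\paragraph{Reconciliation and estimation.} In robust set reconciliation \cite{chen,mm}, Alice and Bob hold sets $S_A$ and $S_B$ of $n$ points each. Bob wants to modify his set so that it is close to Alice's in earth mover's distance ($\EMD$), the cost of a cheapest perfect matching. The result is compared with $\EMD_k(S_A,S_B)$, the least cost of a matching that leaves out $k$ points of each set.

Such a guarantee is relative, so it leaves a basic question unanswered: how far apart are the two sets? The answer tells the parties whether to reconcile, which $k$ to use, and whether the outcome is acceptable. Mitzenmacher and Morgan \cite{mm} point to this estimation problem and report that their methods do not carry over to it. It has been studied for over twenty years. In the plane there is a constant approximation with an arbitrarily small polynomial amount of communication \cite{adiw}. In high dimensions we know of no published protocol that uses $n^{1-\Omega(1)}$ bits and has approximation $o(\log n)$.

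\paragraph{The Hamming cube.} The difficulty is already present on $\{0,1\}^d$ with $d=\Theta(\log n)$. Counting the points on which the sets differ gives an $O(d)$ approximation. No embedding into $\ell_1$ does asymptotically better \cite{kn}, and neither does any protocol with constant communication \cite{aik}.

In \autoref{sec:cube} we achieve approximation $O(c)$ with $2^{O(d\log c/c)}\polylog(n)$ bits, for every $2\le c\le d$. We start from a trivial flow and improve it by rerouting along short walks. The flow is exponentially large, but any one of its entries can be computed with a number of probes polynomial in the size of a Hamming ball of radius $d/c$.

\paragraph{Arbitrary dimension.} Our main result, \autoref{thm:main}, concerns $([\Delta]^d,\ell_q)$ for any fixed $q\in[1,2]$. It gives
\[
\text{approximation } O(c^2\log\log(nd\Delta))\qquad\text{with}\qquad n^{O(\log c/c)}\,\polylog(nd\Delta)\ \text{ bits}.
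\]
Each distance scale can be hashed into a cube of dimension about $\log n$. Adding up one estimate per scale would lose a factor equal to the number of scales. We therefore use the cube protocol only where the number of nearby points grows quickly. Each remaining run of consecutive scales is estimated in one piece, and the loss does not depend on its length. The result also gives a bicriteria estimate of $\EMD_k$ whose communication does not depend on $k$.

\paragraph{Limitations.} In arbitrary dimension we do not reach a constant factor. Our bounds are on communication only. The number of rounds can be comparable to the number of bits, and we do not bound local computation; in \autoref{sec:general} Alice performs an exhaustive search. We prove no new lower bound.

\subsection{Related Work}
Tree embeddings give an $O(d\log\Delta)$ approximation with small sketches \cite{charikar,indyk04}. Andoni, Indyk and Krauthgamer \cite{aik} obtained $O(\log n\log(d\Delta))$. They also showed that approximation $\alpha$ on $\{0,1\}^d$ needs $\Omega(d/\alpha)$ bits. Chen, Jayaram, Levi and Waingarten \cite{cjlw} obtained $\tilde O(\log n)$ with a two-pass streaming algorithm in polylogarithmic space. Their analysis uses the fact that the neighborhood of a point can grow by a factor $n^\delta$ only $1/\delta$ times, and so does ours. We locate this growth with the sampling hierarchy of Thorup and Zwick \cite{tz}. Treating many scales in one piece is the idea behind the planar sketch of Andoni, Do Ba, Indyk and Woodruff \cite{adiw}, which has approximation $O(c)$ and size about $\Delta^{1/c}$.

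Our cube protocol is a local computation algorithm, and the closest work concerns local algorithms for matching \cite{yyi,kmnt,cr}. Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos \cite{kmnt} simulate a growing fractional matching by sampling with early stopping. Cohen and Roghani \cite{cr} introduced exact recursive sampling of the iterates of an optimization method with constant expected branching. Our simulation follows the same principle. Their algorithm estimates matching size up to an $\epsilon$ fraction of the vertices using $(\text{degree})^{O(1/\epsilon)}$ probes, and this exponent is optimal \cite{brr}. That is too expensive here: a $1/d$ fraction of the points can account for most of the cost, and $d^{\Theta(d)}$ exceeds the size of the cube.

We reach the necessary accuracy through a sequence of constant-factor improvements along short augmenting walks, an idea familiar from weighted matching \cite{ps}. The walks are packed by multiplicative weights, as in \cite{gk}. They are chosen by recursive bisection, and we bound the regret one decision at a time, as in counterfactual regret minimization \cite{cfr}.

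\section{Preliminaries / Techniques Used}
The inputs are multisets $S_A,S_B$ of size $n\ge4$, and protocols use public coins. Let $S$ be the set of points occurring in either input. Let $x(v)$ be the multiplicity of $v$ in $S_A$ minus its multiplicity in $S_B$.

For fixed $q\in[1,2]$, the space $\ell_q^d$ embeds linearly into $\ell_1^{O(d)}$ with constant distortion \cite{flm,js}. After scaling, rounding and writing coordinates in unary, this embeds $([\Delta]^d,\ell_q)$ with constant distortion into a Hamming cube of dimension $\poly(d\Delta)$. In the proofs we therefore assume $S\subseteq\{0,1\}^d$, and write $\|u-v\|$ for Hamming distance. Let $\cF$ be the set of $1$-Lipschitz functions $\{0,1\}^d\to\{0,\dots,d\}$. Duality and integrality for minimum-cost flows give
\begin{equation}\label{eq:dual}
\EMD(S_A,S_B)=\max_{f\in\cF}\langle f,x\rangle .
\end{equation}

\subsection{Locality Sensitive Hash Functions}
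We use the hash of Kushilevitz, Ostrovsky and Rabani \cite{kor}. To draw a \emph{hash bit of scale $r$}, select each coordinate an independent $\mathrm{Poisson}(1/r)$ number of times and take the parity of the selected bits. Two points at distance $t$ receive different values with probability $(1-\exp(-2t/r))/2$, and
\begin{equation}\label{eq:hash}
\tfrac25\min(t/r,1)\ \le\ \tfrac12(1-\exp(-2t/r))\ \le\ \min(t/r,1).
\end{equation}
As with the multi-scale families of \cite{mm}, it matters that the probability is controlled at all distances below $r$.

\subsection{Sampling from a Difference}
The $\ell_1$ sampler of \cite{jw} and the $\ell_1$ sketch of \cite{indyk06} give the following protocols.

\begin{fact}\label{fact:sample}
Let $\xi$ be the difference of two integer vectors, one held by each party, whose dimension and absolute entries are at most $N$. With $\epsilon^{-2}\polylog(N/(\epsilon\zeta))$ bits, the parties can estimate $\|\xi\|_1$ within a factor $1\pm\epsilon$ with probability $1-\zeta$. If $\xi\ne0$, then with $\polylog(N/\zeta)$ bits they can draw an index whose law is within total variation distance $\zeta$ of $|\xi|/\|\xi\|_1$.
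\end{fact}

We always take $\zeta$ much smaller than the reciprocal of the number of draws, and then treat the draws as exact.

\section{The Hamming Cube}\label{sec:cube}

We first define a version of the problem in which mass may be discarded for a penalty.

\begin{definition}[Truncated cost]
Add a vertex $\bot$ to $\{0,1\}^D$. Join adjacent cube vertices by arcs of length $1$ in both directions. Join each cube vertex to $\bot$ by arcs of length $p$ in both directions. Write $|e|$ for the length of an arc $e$ and $\bar e$ for its reverse. For $y\colon\{0,1\}^D\to\mathbb R$, a \emph{flow} is a nonnegative function $F$ on arcs with net outflow $y(v)$ at every cube vertex $v$. Its cost is $\cost(F)=\sum_e|e|F_e$, and $\OPT_p(y)$ is the minimum cost.
\end{definition}

We always cancel opposite flow, so that $\min(F_e,F_{\bar e})=0$. By duality, $\OPT_p(y)$ is the maximum of $\langle G,y\rangle$ over $1$-Lipschitz functions $G$ with $|G|\le p$. Hence, for $1\le p\le p'$,
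\begin{equation}\label{eq:penalty}
\|y\|_1/2\le\OPT_p(y)\le\OPT_{p'}(y)\le(p'/p)\OPT_p(y).
\end{equation}
Put $H(\ell)=\ell(1+\ln(1+D/\ell))$. A ball of radius $\ell$ has at most $\exp(H(\ell))$ vertices. The function $H$ is increasing, and for $K\ge1$ and $j\ge0$,
\begin{equation}\label{eq:H}
H(K\ell)\le KH(\ell),\qquad H(\ell/2^j)\le(1+j)2^{-j}H(\ell).
\end{equation}
Also $D,p\le\exp(H(p))$. We measure distances to an arc from its nearest cube endpoint. Thus $2^{O(H(p))}$ arcs lie within distance $O(p)$ of any vertex.

The protocol appears in Algorithm~\ref{alg:cube}. It is built from \emph{passes}, defined below, each of which turns one flow into another.

\begin{algorithm}[h]
\caption{Cube Protocol}\label{alg:cube}
\begin{itemize}
\item Begin with the flow that uses only the arcs at $\bot$.
\item For $p'=1,2,4,\dots,p$, apply $50$ passes with penalty $p'$. Let $\Theta$ be the cost of the final flow.
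\item Alice estimates $\Theta$ by probing that flow at random arcs. She evaluates the passes only as far as these probes require, and asks Bob whenever she needs an entry of $y$.
\end{itemize}
\end{algorithm}

\begin{theorem}\label{thm:cube}
Let $\bar y$ be the difference of the multiplicity vectors of two $n$-point multisets in $\{0,1\}^D$, one held by each party. Let $y=\chi\bar y$, where Alice knows $\chi\colon\{0,1\}^D\to[0,1]$. Let $1\le p\le D$ be a power of two and $0<\epsilon,\zeta<1/2$. In Algorithm~\ref{alg:cube},
\[
\Theta\ge\OPT_p(y)\qquad\text{and}\qquad\E\Theta\le34\,\OPT_p(y).
\]
With probability $1-\zeta$, Alice learns $\Theta$ up to $\pm\epsilon\|\bar y\|_1$. The expected communication is $2^{O(H(p))}\epsilon^{-2}\polylog(n/(\epsilon\zeta))$ bits.
\end{theorem}

For inputs in $\{0,1\}^d$ we have $\EMD(S_A,S_B)=\OPT_d(x)$. Take $\chi=1$ and $\epsilon=1/4$, and let $p$ be the largest power of two not exceeding $d/c$. Then \eqref{eq:penalty} and Markov's inequality give the following.

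\begin{corollary}
For $2\le c\le d$, the earth mover's distance on $\{0,1\}^d$ can be approximated within a factor $O(c)$, with probability at least $2/3$, using $2^{O(d\log c/c)}\polylog(n)$ bits.
\end{corollary}

We now define a pass on a flow $F$ with penalty $p$. Write $H=H(p)$. The \emph{capacity} of an arc is $\kappa_e=F_{\bar e}$. This is the amount that can be sent along $e$ while cancelling existing flow. The pass looks for closed walks that mostly cancel flow.

A \emph{segment} is a triple $\sigma=(u,v,\ell)$ with $1\le\ell\le200p$ such that some cube walk of exactly $\ell$ steps leads from $u$ to $v$. A \emph{route} of $\sigma$ is such a walk together with the arcs $(\bot,u)$ and $(v,\bot)$. Its length is $|\sigma|=\ell+2p$. The \emph{level} of $\sigma$ is $\lceil\log_2\ell\rceil$. For $\ell\ge2$, a \emph{midpoint} of $\sigma$ is a vertex $z$ for which the two \emph{halves} $(u,z,\lfloor\ell/2\rfloor)$ and $(z,v,\lceil\ell/2\rceil)$ are segments. Both halves have lower level than $\sigma$.

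The pass runs for rounds $t=0,\dots,T-1$. Each segment has a weight $w_t(\sigma)$ and, if $\ell\ge2$, a distribution $\pi_t(\cdot\mid\sigma)$ on its midpoints. Choosing midpoints recursively and independently produces a random route of $\sigma$. Let $n_t(\sigma,e)$ be the expected number of times it uses $e$. Define the \emph{load} and the \emph{freshness} of an arc by
\[
\Lambda_t(e)=\sum_\sigma w_t(\sigma)n_t(\sigma,e),\qquad
a_t(e)=\exp\Big(-\sum_{r\le t}\Lambda_r(e)/\kappa_e\Big),
\]
with $a_t(e)=0$ if $\kappa_e=0$. The \emph{score} of a segment is the average freshness of its random route,
\[
\bar s_t(\sigma)=\frac1{|\sigma|}\sum_e|e|\,n_t(\sigma,e)\,a_t(e).
\]
Let $s_t(\sigma)$ be the corresponding average over the $\ell$ cube steps only. Let $s_t(\sigma,z)$ be that average when the first midpoint is fixed to be $z$. For $\sigma$ of level $j$, the updates are
\begin{equation}\label{eq:update}
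w_{t+1}(\sigma)=w_t(\sigma)\big(\tfrac13+\bar s_t(\sigma)\big),\qquad
\pi_{t+1}(z\mid\sigma)=\pi_t(z\mid\sigma)\big(1+\eta_j(s_t(\sigma,z)-s_t(\sigma))\big),
\end{equation}
where $\eta_j=\sqrt{H(2^j)/T}$.

Initially $\pi_0$ is uniform and $w_0(\sigma)=\kappa^*(\sigma)/M$, where $\kappa^*(\sigma)$ is the largest capacity within distance $200p$ of $u$. Each arc is that close to $2^{O(H)}$ segments, so we can fix $M=2^{O(H)}$ such that
\begin{equation}\label{eq:initial}
U_0:=\sum_\sigma w_0(\sigma)|\sigma|\le10^{-3}\cost(F).
\end{equation}
We then take $T=\lceil KH\rceil$ for a sufficiently large absolute constant $K$. By \eqref{eq:H}, $\sum_j\sqrt{H(2^j)}=O(\sqrt H)$, so we may assume
\begin{equation}\label{eq:rates}
\textstyle\sum_j\eta_j\le1/40.
\end{equation}
This is the purpose of bisection. Giving each walk its own weight would take about $p\log D$ rounds, and each round will multiply the number of probes by a constant.

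Finally we replace the loads by samples. For each $\sigma$ and $t<T$, perform $N$ independent \emph{trials}, for a sufficiently large $N=2^{O(H)}$. A trial succeeds with probability $w_t(\sigma)/(2^tw_0(\sigma))$. If it succeeds, it draws a route of $\sigma$ using $\pi_t$ and adds $2^tw_0(\sigma)/N$ units of flow along it. Segments with $w_0(\sigma)=0$ are skipped. Since routes are closed, the result $F'$ is again a flow.

The next two lemmas are proved in \autoref{app:cube}. The first says that a pass makes progress.

\begin{restatable}{lemma}{lemprogress}\label{lem:progress}
$\E\cost(F')\le0.97\,\cost(F)+\frac12\OPT_p(y)$.
\end{restatable}

Evaluating \eqref{eq:update} numerically could require reading the entire cube. The second lemma holds because a trial needs only random bits with the right probabilities, and these are much cheaper.

\begin{restatable}{lemma}{lemsimulate}\label{lem:simulate}
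For every $F$, a trial can be performed exactly with an expected $2^{O(H)}$ probes to $F$.
\end{restatable}

\begin{proof}[Proof of \autoref{thm:cube}]
Every pass produces a flow, so $\Theta\ge\OPT_p(y)$. At penalty $1$ the initial flow costs at most $2\OPT_1(y)$. Doubling the penalty at most doubles the cost and does not decrease the optimum. By \autoref{lem:progress}, $50$ passes turn expected cost $C$ into expected cost at most $C/4+17\OPT_{p'}(y)$. Induction gives $\E\Theta\le34\OPT_p(y)$.

An entry of $F'$ is determined by two entries of $F$ and the $2^{O(H(p'))}$ trials of nearby segments. Alice performs each trial when it is first needed, with fresh randomness, and stores the result. Conditional on $F$ and on all earlier probes, a probe to $F'$ then causes an expected $2^{O(H(p'))}$ probes to $F$. These factors multiply over the passes. Since $\sum_{p'}H(p')=O(H(p))$ by \eqref{eq:H}, a probe to the final flow causes an expected $2^{O(H(p))}$ probes to $y$. Each of those takes $O(D+\log n)$ bits.

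In any pass, $F'_e$ is at most $2^{O(H(p'))}$ times the largest entry of $F$ within distance $O(p')$. So there is a radius $\varrho=O(p)$ such that the final flow $F$ satisfies $F_e\le2^{O(H(p))}\mu_e$, where $\mu_e$ is the sum of $|\bar y(v)|$ over vertices within distance $\varrho$ of $e$. Assume $\bar y\ne0$, since otherwise $\Theta=0$. Draw $v$ from $|\bar y|/\|\bar y\|_1$, and draw $e$ uniformly from the $N_\varrho$ arcs within distance $\varrho$ of $v$. The variable $N_\varrho|e|F_e/\mu_e$ lies in $[0,2^{O(H(p))}]$ and has mean $\Theta/\|\bar y\|_1$. Hoeffding's inequality and \autoref{fact:sample} now give the claimed estimate and communication.
\end{proof}

\section{Arbitrary Dimension}\label{sec:general}

\subsection{The Protocol}
Let $R_0$ be the least power of two that is at least $d$. The \emph{scales} are $r=1/4,1/2,1,\dots,R_0$, and $L$ is their number. Let $D=\lceil K'\log(nL)\rceil$ for a large constant $K'$. Let $\lambda$ be the least power of two that is at least $DL$, and put $\theta=10^{-3}$. We may assume $D\ge10^4$, so that $\theta\lambda\ge10$.

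For every power of two $r\in[1/4,\lambda R_0]$, let $\phi_r$ consist of $D$ independent hash bits of scale $r$. Define
\[
h_r(u,v)=\|\phi_r(u)-\phi_r(v)\|/D,\qquad \Phi_r=(\phi_r,\phi_{2r},\phi_{\lambda r}),\qquad m_r=r(h_r+h_{2r}+h_{\lambda r}).
\]
By \eqref{eq:hash},
\begin{equation}\label{eq:mean}
\E[r\,h_r(u,v)]\le\|u-v\|,\qquad \E\,m_r(u,v)\le2\|u-v\|,\qquad m_r(u,v)\le3r.
\end{equation}
The \emph{cell} of $v$ at scale $r$ is identified by the label $(\phi_{r'}(v))_{r'\ge r}$ and contains all points with that label. Cells form a forest, with larger scales nearer the roots.

Fix an integer $2\le c\le\log_2n$. Let $Z_0$ be the set of Alice's points. For $0<i<c$, she forms $Z_i$ by keeping each point of $Z_{i-1}$ with probability $n^{-1/c}$. Put $Z_c=\emptyset$. Let $\rho_i(v)$ be the distance from $v$ to $Z_i$, so that $\rho_0\le\dots\le\rho_c=\infty$.

Let $\psi$ equal $1$ on $[0,2\theta]$, equal $0$ on $[3\theta,\infty]$, and be linear in between. For $0\le i<c$, define
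\[
\omega_{i,r}=\psi_{i,r}\,(1-\psi_{i+1,\lambda r}),\quad\text{where}\quad
\psi_{j,r}(v)=\psi\Big(\min_{z\in Z_j}h_r(v,z)\Big),
\]
and put $\chi_r=\max(0,1-\sum_i\omega_{i,r})$. Alice can evaluate $\omega_{i,r}(v)$ and $\chi_r(v)$ from $\Phi_r(v)$. Roughly, $\omega_{i,r}(v)=1$ means that $Z_i$ is dense near $v$ at scale $r$, and yet few points of $Z_i$ lie within the much larger distance $\theta\lambda r$. The function $\chi_r$ marks the places where this holds for no $i$.

The protocol estimates two kinds of quantities. For the first kind, let $\bar y_r(w)=\sum_{v:\Phi_r(v)=w}x(v)$ on the cube $\{0,1\}^{3D}$, and put
\[
V_r=\frac rD\,\OPT_D(\chi_r\bar y_r).
\]
For the second kind, given $f\in\cF$, let
\[
g^f_{i,r}(v)=\min\{f(z)+40r\,h_r(z,v):z\in Z_i,\ h_r(z,v)\le1/4\}.
\]
We take this to be $0$ if $r=2R_0$ or if the set is empty. Put $t^f_{i,r}=\omega_{i,r}(g^f_{i,r}-g^f_{i,2r})$. A cell of scale $R$ is an \emph{$i$-region} if on that cell $\psi_{i+1,R}<1$ and $\psi_{i+1,R'}=1$ for all $R'>R$. The $i$-regions are disjoint. Put
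\[
W_i=\sum_{i\text{-regions }P}\ \max_{f\in\cF}\ \sum_{v\in P}x(v)\sum_r t^f_{i,r}(v).
\]
The sum over scales is inside the maximum. This is why a long run of scales will be charged only once.

\begin{algorithm}[h]
\caption{General Protocol}\label{alg:main}
\begin{itemize}
\item The parties draw the hashes, and Alice draws the sets $Z_i$. Let $p$ be the largest power of two not exceeding $D/c$, and let $\epsilon=10^{-4}/(c\lambda^2)$.
\item For each scale $r$, they run Algorithm~\ref{alg:cube} on $\chi_r\bar y_r$ with parameters $p$ and $\epsilon$. Let $\widehat V_r$ be $r/p$ times the result.
\item For each $i<c$, they compute an estimate $\widehat W_i$ by sampling cells, as in \autoref{lem:regions}.
\item Alice announces $2\big(140\sum_r\widehat V_r+\sum_i\widehat W_i\big)$.
\end{itemize}
\end{algorithm}

\begin{theorem}\label{thm:main}
Fix $q\in[1,2]$. For every integer $2\le c\le\log_2n$, there is a protocol on $([\Delta]^d,\ell_q)$ that uses $n^{O(\log c/c)}\polylog(nd\Delta)$ bits and, with probability at least $2/3$, outputs $E$ with
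\[
\EMD(S_A,S_B)\le E\le O(c^2\log\log(nd\Delta))\cdot\EMD(S_A,S_B).
\]
\end{theorem}

Taking $c$ constant, or $c=\Theta(\log\log n)$, gives the bounds in the abstract.

\begin{corollary}
Let $d,\Delta\le\poly(n)$. For every constant $\delta>0$ there is an $O(\log\log n)$ approximation using $O(n^\delta)$ bits. There is also an $O((\log\log n)^3)$ approximation using $n^{o(1)}$ bits.
\end{corollary}

We can also estimate the benchmark of robust set reconciliation. Here $\EMD_k=0$ for $k\ge n$.

\begin{restatable}{corollary}{coroutliers}\label{cor:outliers}
For every $k\ge1$, with the communication and success probability of \autoref{thm:main}, the parties can compute $E$ with
$\EMD_{\alpha k}(S_A,S_B)\le E\le\alpha\,\EMD_k(S_A,S_B)$, where $\alpha=O(c^2\log\log(nd\Delta))$.
\end{restatable}

\subsection{Analysis}
Call the hashes and the sets $Z_i$ \emph{good} if the following hold.
\begin{enumerate}
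\item[(G1)] For all $u,v\in S$ and all $r$, $h_r(u,v)$ is within $\theta/10$ of its mean.
\item[(G2)] For all $v\in S$ and $i<c$, at most $\beta=O(n^{1/c}\log n)$ points of $Z_i$ are at distance less than $\rho_{i+1}(v)$ from $v$.
\end{enumerate}
Both hold with probability at least $0.98$. For (G1), use Hoeffding's inequality and a union bound. For (G2) with $i<c-1$, the $\beta$ points of $Z_i$ nearest to $v$ all miss $Z_{i+1}$ with probability at most $\exp(-\beta n^{-1/c})$. For $i=c-1$, use $\E|Z_{c-1}|\le n^{1/c}$.

We need three lemmas, which are proved in \autoref{app:general}. We abbreviate $\EMD(S_A,S_B)$ to $\EMD$. The first lemma splits an optimal function in \eqref{eq:dual} into pieces that the $V_r$ and $W_i$ account for.

\begin{restatable}{lemma}{lemlower}\label{lem:lower}
On the good event, $\EMD\le140\sum_rV_r+\sum_iW_i$.
\end{restatable}

The second charges these quantities to the pairs of an optimal matching.

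\begin{restatable}{lemma}{lemupper}\label{lem:upper}
There is a random variable $\Gamma\ge0$ with $\E\Gamma=O(c\log\lambda)\,\EMD$ such that $\sum_rV_r+\sum_iW_i\le\Gamma$ on the good event.
\end{restatable}

For the third, let $\xi(Q)=r\sum_{v\in Q}x(v)$ for each cell $Q$ of scale $r\le R_0$.

\begin{restatable}{lemma}{lemregions}\label{lem:regions}
There is a protocol using $n^{1/c}\poly(\lambda/\epsilon)$ bits that, on the good event, estimates $W_i$ up to $\pm\epsilon\|\xi\|_1$ with probability at least $1-1/(100c)$.
\end{restatable}

\begin{proof}[Proof of \autoref{thm:main}]
Run Algorithm~\ref{alg:main}, using $\zeta=1/(100L)$ in \autoref{thm:cube}. Let $\Theta_r$ be the final cost at scale $r$, and put $V'_r=(r/p)\Theta_r$. Since $D/p\le2c$, \eqref{eq:penalty} gives $V'_r\ge V_r$ and $\E V'_r\le68cV_r$, conditional on the hashes and the sets $Z_i$.

If all estimates succeed, the output differs from $2(140\sum_rV'_r+\sum_iW_i)$ by at most twice
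\[
\mathrm{Err}=140\epsilon\sum_r\frac rp\|\bar y_r\|_1+c\epsilon\|\xi\|_1 .
\]
A matched pair $(a,b)$ contributes at most $2Dm_r(a,b)/r$ to $\|\bar y_r\|_1$. It contributes at most $4D\sum_RRh_R(a,b)$ to $\|\xi\|_1$, where the sum has $L+\log_2\lambda$ terms. By \eqref{eq:mean}, $\E[\mathrm{Err}]\le16c\lambda^2\epsilon\,\EMD$. Hence $\mathrm{Err}\le\EMD/2$ with probability at least $0.99$.

In that case, on the good event, \autoref{lem:lower} shows that the output is at least $\EMD$. By \autoref{lem:upper} and two applications of Markov's inequality, the output is $O(c^2\log\lambda)\EMD$, except with a further probability $0.02$. Here $\lambda=\polylog(nd\Delta)$.

In dimension $3D$ we have $H(p)=O(D\log c/c)$. The expected communication is therefore $n^{O(\log c/c)}\polylog(nd\Delta)$. The parties stop if they exceed $100$ times this bound. All the failure probabilities sum to less than $1/3$.
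\end{proof}

\section{Conclusion}
With interaction, $n^\delta$ bits suffice to estimate high-dimensional earth mover's distance exponentially more accurately than tree embeddings allow. The remaining factor $\log\log n$ has one source: near a jump in the number of neighbors, we estimate $O(\log\lambda)$ scales separately. Estimating them jointly would give a constant factor in every dimension. We also do not know how many rounds our bounds require, or whether polylogarithmic communication suffices when rounds are unrestricted.

\appendix

\section{Missing Proofs for the Hamming Cube}\label{app:cube}

\lemprogress*
\begin{proof}
Let $\Lambda=\sum_{t<T}\Lambda_t$ and $a=a_{T-1}$. Define
\[
U=\sum_e|e|\Lambda(e)=\sum_{t<T}\sum_\sigma w_t(\sigma)|\sigma|,\qquad
J=\sum_e|e|\kappa_e(1-a(e)).
\]
We show that adding $\Lambda$ saves about $J/2$, then that $J$ is large, and finally that sampling loses little.

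\emph{The saving.} Sending $\Lambda(e)$ along $e$ cancels $\min(\Lambda(e),\kappa_e)\ge\kappa_e(1-a(e))$ units of flow. So after cancellation, $F+\Lambda$ costs at most $\cost(F)+U-2J$. For $\kappa_e>0$, with $a_{-1}(e)=1$,
\[
\kappa_e(a_{t-1}(e)-a_t(e))=\kappa_ea_t(e)\big(\exp(\Lambda_t(e)/\kappa_e)-1\big)\ge a_t(e)\Lambda_t(e).
\]
Multiply by $|e|$, sum, and use $w_t\bar s_t=w_{t+1}-w_t/3$. This gives
\[
J\ge\sum_{t<T}\sum_\sigma|\sigma|w_t(\sigma)\bar s_t(\sigma)\ge\tfrac23U-U_0.
\]
Therefore
\begin{equation}\label{eq:saving}
\cost(F+\Lambda)\le\cost(F)+\tfrac32U_0-\tfrac12J.
\end{equation}

\emph{No route stays fresh.} We claim that on every route, the length-weighted average of $a$ is at most $0.9$.

First we bound the weights from above. Since $\Lambda_t(e)a_t(e)\le\kappa_e$,
\[
w_t(\sigma)\bar s_t(\sigma)\le\sum_{e:\,n_t(\sigma,e)>0}\Lambda_t(e)a_t(e)\le2^{O(H)}\kappa^*(\sigma).
\]
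Thus $w_{t+1}(\sigma)\le w_t(\sigma)/3+2^{O(H)}\kappa^*(\sigma)$, and so
\begin{equation}\label{eq:cap}
w_T(\sigma)\le2^{O(H)}w_0(\sigma),
\end{equation}
where the implicit constant does not depend on $T$.

Next, consider a segment $\sigma$ of level $j\ge1$ and a midpoint $z$. Put $\delta_t=s_t(\sigma,z)-s_t(\sigma)\in[-1,1]$. There are at most $\exp(H(2^j))$ midpoints, and $\ln(1+b)\ge b-b^2$ for $|b|\le1/2$. Hence
\[
0\ge\ln\pi_T(z\mid\sigma)\ge-H(2^j)+\eta_j\sum_{t<T}\delta_t-\eta_j^2T,
\]
which gives $\sum_{t<T}\delta_t\le2\eta_jT$.

Suppose now that some route of $\sigma$ violates the claim. It contains an arc of positive capacity, so $w_0(\sigma)>0$. Freshness never increases, so the route has average freshness above $0.9$ in every round. Apply the last inequality to its midpoints recursively, noting that $s_t(\sigma,z)$ is the length-weighted average of $s_t$ over the two halves. By \eqref{eq:rates},
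\[
\sum_{t<T}\bar s_t(\sigma)\ge0.9T-2T\sum_j\eta_j\ge0.85T.
\]
Concavity gives $\ln(\frac13+s)\ge s\ln\frac43-(1-s)\ln3$ on $[0,1]$. Therefore $w_T(\sigma)\ge\exp(0.07T)w_0(\sigma)$. For large $K$ this contradicts \eqref{eq:cap}, and the claim follows.

\emph{Comparison with the optimum.} Let $F^*$ be an optimal flow. Then $\kappa+F^*$ is a nonnegative circulation, so it is a nonnegative combination of directed simple cycles. We show that the length-weighted average of $a$ on each cycle is at most $0.92$.
\begin{itemize}
\item A cycle $\bot\to u\to\bot$ has an arc of capacity zero, so its average is at most $1/2$.
\item Any other cycle through $\bot$ with at most $200p$ cube steps is a route.
\item For the remaining cycles, cut the cube steps into walks of between $100p$ and $200p$ steps. If the cycle avoids $\bot$, first repeat it until it is long enough. Complete each walk to a route. These routes cover the cycle and are longer in total by a factor of at most $1.02$. Since $a\ge0$, the average on the cycle is at most $0.9\cdot1.02\le0.92$.
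\end{itemize}
It follows that
\[
\cost(F)-J=\sum_e|e|\kappa_ea(e)\le0.92\,(\cost(F)+\OPT_p(y)),
\]
and so $J\ge0.08\,\cost(F)-\OPT_p(y)$.

\emph{Sampling.} The trials for $(\sigma,t)$ add an expected $w_t(\sigma)n_t(\sigma,e)$ to the arc $e$. The standard deviation is at most $200p\cdot2^tw_0(\sigma)/\sqrt N$. Multiply by $|e|$ and sum over $t<T$ and the $2^{O(H)}$ relevant arcs. For large enough $N=2^{O(H)}$, the total is at most $w_0(\sigma)$. Sampling therefore raises the expected cost by at most $U_0$. By \eqref{eq:initial} and \eqref{eq:saving},
\[
\E\cost(F')\le(1+0.0025-0.04)\cost(F)+\tfrac12\OPT_p(y).\qedhere
\]
\end{proof}

\lemsimulate*
\begin{proof}
A \emph{coin} for a number in $[0,1]$ is a procedure that returns $1$ with exactly that probability. By induction on $t$, we construct a sampler for $\pi_t$, a coin for $a_t(e)$, and coins for the scores. Every call uses fresh randomness.

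\emph{Score coins.} For $s_t(\sigma)$, draw a midpoint from $\pi_t$, choose a half with probability proportional to its number of steps, and repeat. On reaching a single arc $e$, flip the coin for $a_t(e)$. For $s_t(\sigma,z)$, use $z$ as the first midpoint. For $\bar s_t(\sigma)$, first choose among the walk and the two arcs at $\bot$ in proportion to length. Each score coin uses one arc coin and at most one midpoint draw per level.

\emph{Midpoints.} Sampling from $\pi_0$ needs no probes. To sample from $\pi_{t+1}(\cdot\mid\sigma)$ at level $j$, draw $z$ from $\pi_t(\cdot\mid\sigma)$. With probability $\eta_j$, also draw an independent $z'$, flip the coin for $s_t(\sigma,z')$, and replace $z$ by $z'$ if it shows $1$. A midpoint $z$ is returned with probability $\pi_t(z\mid\sigma)(1-\eta_js_t(\sigma)+\eta_js_t(\sigma,z))$, as required.

\emph{Chains.} A \emph{chain} ending at a cube arc $e$ is a sequence $\sigma_1,z_1,\sigma_2,\dots,z_{k-1},\sigma_k$. Here $z_i$ is a midpoint of $\sigma_i$, the segment $\sigma_{i+1}$ is a specified one of the resulting halves, and $\sigma_k$ is the single step $e$. A chain ending at an arc at $\bot$ is just a segment $\sigma_1$ whose routes use that arc. Give a chain $C$ the weight
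\[
\wt_t(C)=w_t(\sigma_1)\prod_{i<k}\pi_t(z_i\mid\sigma_i).
\]
Then $\Lambda_t(e)$ is the total weight of the chains ending at $e$. Let $\nu_i$ be the rate $\eta_j$ at the level of $\sigma_i$. For a chain of positive weight, \eqref{eq:update} gives
\[
\frac{\wt_{t+1}(C)}{2\,\wt_t(C)}
=\Big(\frac23\prod_{i<k}(1+\nu_i)\Big)\Big(\frac14+\frac34\bar s_t(\sigma_1)\Big)
\prod_{i<k}\frac{(1-\nu_i)+\nu_is_t(\sigma_i,z_i)+\nu_i(1-s_t(\sigma_i))}{1+\nu_i}.
\]
The first factor is a known number, and it is less than $1$ by \eqref{eq:rates}. Every other factor is a convex combination of $1$, scores, and complements of scores. So we obtain a coin for this ratio from an expected $3/4+2\sum_j\eta_j\le1$ score coins of round $t$. We call it the \emph{round-$t$ test} of $C$.

\emph{Arc coins.} To flip a coin for $a_t(e)$, first read $F$ within distance $O(p)$ of $e$. This takes $2^{O(H)}$ probes, and it determines $\kappa_e$ and $\wt_0(C)$ for all chains ending at $e$. Return $0$ if $\kappa_e=0$. Otherwise run stages $b=0,\dots,t$ in order. In stage $b$, create $\mathrm{Poisson}(2^b\wt_0(C)/\kappa_e)$ tokens for each such chain. Subject each token to the tests of rounds $0,\dots,b-1$ in order, and discard it at its first failure. If any token survives, stop and return $0$. If no stage has a survivor, return $1$.

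By Poisson thinning, the number of stage-$b$ tokens that pass their first $r$ tests is Poisson with mean $2^{b-r}\Lambda_r(e)/\kappa_e$. So stage $b$ has no survivor with probability $\exp(-\Lambda_b(e)/\kappa_e)$, and the coin is correct. It uses tests only from rounds before $t$.

For $r<b$, stage $b$ is reached with probability at most $\exp(-\Lambda_r(e)/\kappa_e)$, independently of its own tokens. The expected number of round-$r$ tests is thus at most
\begin{equation}\label{eq:tests}
\sum_{b=r+1}^t2^{b-r}\,\frac{\Lambda_r(e)}{\kappa_e}\exp\Big(-\frac{\Lambda_r(e)}{\kappa_e}\Big)\le2^{t-r}.
\end{equation}

\emph{Cost.} We count all arc coins flipped, including those in recursive calls. Let $A_t$ be the largest expected count for an arc coin of round $t$. Let $X_{j,t}$ be the largest expected count for a draw from $\pi_t$ at level $j$. A score coin of round $t$ then has expected count at most $B_t=A_t+\sum_jX_{j,t}$. Whether a call is made is independent of that call's own randomness, so
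\[
X_{j,t+1}\le X_{j,t}+\eta_j(X_{j,t}+B_t),\qquad A_t\le1+\sum_{r<t}2^{t-r}B_r,
\]
where the second bound uses \eqref{eq:tests}. We have $B_0=1$, and \eqref{eq:rates} gives
\[
B_t\le1+2B_{t-1}+\sum_{r<t}2^{t-r}B_r.
\]
By induction, $B_t\le10^t$.

A trial succeeds with probability $\prod_{r<t}(\frac16+\frac12\bar s_r(\sigma))$, which we realize with at most $T$ score coins. Its route needs at most $200p$ midpoint draws. The expected number of probes is at most $(T+200p)10^T2^{O(H)}=2^{O(H)}$.
\end{proof}

\section{Missing Proofs for Arbitrary Dimension}\label{app:general}

In the lemmas below, all pointwise statements assume the good event and concern points of $S$. From (G1) and \eqref{eq:hash},
\begin{align}
h_r(u,v)\le1/4&\ \Rightarrow\ \|u-v\|\le r,& h_r(u,v)=0&\ \Rightarrow\ \|u-v\|\le\theta r/4,\label{eq:close}\\
\rho_i(v)\le\theta r&\ \Rightarrow\ \psi_{i,r}(v)=1,& \rho_i(v)\ge10\theta r&\ \Rightarrow\ \psi_{i,r}(v)=0.\label{eq:psi}
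\end{align}
Consequently
\begin{equation}\label{eq:omega}
\omega_{i,r}(v)>0\ \Rightarrow\ \rho_i(v)<10\theta r\ \text{ and }\ \rho_{i+1}(v)>\theta\lambda r\ge10r.
\end{equation}
For given $v$ and $r$ this holds for at most one $i$, so $\chi_r+\sum_i\omega_{i,r}=1$ on $S$. Two further facts are immediate from the definitions:
\begin{gather}
|\omega_{i,r}(u)-\omega_{i,r}(v)|\le m_r(u,v)/(\theta r),\label{eq:omegalip}\\
\omega_{i,r}(v)>0\ \Rightarrow\ v\text{ lies in an $i$-region of scale at least }\lambda r.\label{eq:inregion}
\end{gather}

We first combine the functions $g^f_{i,r}$ into a single approximation of $f$ at each scale.

\begin{lemma}\label{lem:approx}
For each $f\in\cF$ there are functions $g_r$ on $S$, for $r=1/4,\dots,2R_0$, with the following properties. Write $\delta_r=g_r-g_{2r}$.
\begin{enumerate}
\item[(i)] $g_{1/4}=f$ and $g_{2R_0}=0$, so $f=\sum_r\delta_r$ on $S$.
\item[(ii)] $|g_r(u)-g_r(v)|\le\|u-v\|+40r\,h_r(u,v)$.
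\item[(iii)] $|\delta_r|\le7r$ and $|\delta_r(u)-\delta_r(v)|\le140\,m_r(u,v)$.
\item[(iv)] $t^f_{i,r}=\omega_{i,r}\delta_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The \emph{rank} of $z\in S$ is the largest $i$ with $z\in Z_i$, or $-1$ if there is none. Let $b_r(z)=3r$ if some point of higher rank lies within distance $2r$ of $z$, and let $b_r(z)=0$ otherwise. Put $g_{2R_0}=0$, and for $r\le R_0$ put
\[
g_r(v)=\min\{f(z)+b_r(z)+40r\,h_r(z,v):z\in S,\ h_r(z,v)\le1/4\}.
\]
The point $v$ is a candidate, and by \eqref{eq:close} every candidate is within distance $r$ of $v$. Hence
\begin{equation}\label{eq:g}
f(v)-r\le g_r(v)\le f(v)+3r.
\end{equation}
This also holds for $r=2R_0$. For $r=1/4$ the only candidate is $v$ and $b_r(v)=0$, which proves (i).

A minimizer $z$ for $v$ satisfies $f(v)-r+40rh_r(z,v)\le f(v)+3r$, so $h_r(z,v)\le1/10$. It is therefore a candidate for every $u$ with $h_r(u,v)\le1/10$. By symmetry,
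\begin{equation}\label{eq:local}
h_r(u,v)\le1/10\ \Rightarrow\ |g_r(u)-g_r(v)|\le40r\,h_r(u,v).
\end{equation}
If $h_r(u,v)>1/10$, then \eqref{eq:g} bounds the difference by $\|u-v\|+4r$. This proves (ii).

The bound $|\delta_r|\le7r$ follows from \eqref{eq:g}. If $h_r(u,v)$ and $h_{2r}(u,v)$ are both at most $1/10$, the second part of (iii) follows from \eqref{eq:local}. Otherwise $140m_r(u,v)\ge14r$, and it follows from the first part.

For (iv), suppose $\omega_{i,r}(v)>0$, and let $r'\in\{r,2r\}$ with $r'\le R_0$. By \eqref{eq:omega}, some $z_0\in Z_i$ is within $10\theta r$ of $v$, and no point of $Z_{i+1}$ is within $10r$ of $v$. So a candidate $z\in Z_i$ has $b_{r'}(z)=0$. A candidate $z\notin Z_i$ is within $2r'$ of $z_0$, so it has $b_{r'}(z)=3r'$ and value at least $f(v)+2r'$. Finally $h_{r'}(z_0,v)\le10.1\theta$, so $z_0$ is a candidate of value less than $f(v)+r'$. Thus the minimum is attained in $Z_i$, and $g_{r'}(v)=g^f_{i,r'}(v)$.
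\end{proof}

\lemlower*
\begin{proof}
By duality, $V_r$ is the maximum of $\sum_vx(v)\chi_r(v)G(\Phi_r(v))$ over $(r/D)$-Lipschitz functions $G$ on $\{0,1\}^{3D}$ with $|G|\le r$. Take $f$ optimal in \eqref{eq:dual}. By \autoref{lem:approx},
\[
\EMD=\sum_r\langle\chi_r\delta_r,x\rangle+\sum_i\Big\langle\sum_rt^f_{i,r},x\Big\rangle.
\]
By part (iii), $\delta_r(v)/140$ is an $(r/D)$-Lipschitz function of $\Phi_r(v)$ bounded by $r$. A real function extends from a subset to the whole cube with the same Lipschitz constant and bound. So $\langle\chi_r\delta_r,x\rangle\le140V_r$. By \eqref{eq:inregion}, $\sum_rt^f_{i,r}$ vanishes outside the $i$-regions, so its inner product with $x$ is at most $W_i$.
\end{proof}

\lemupper*
\begin{proof}
Fix an optimal matching. Choose a maximizer $G_r$ for each $V_r$, and a maximizer $f_P$ for each region in each $W_i$. Let $\tau_i(v)=\sum_rt^{f_P}_{i,r}(v)$ if $v$ lies in the $i$-region $P$, and $\tau_i(v)=0$ if it lies in none. Put $\gamma_r=\chi_r\cdot(G_r\circ\Phi_r)$. Then $\sum_rV_r+\sum_iW_i$ is the sum over matched pairs $(a,b)\in S_A\times S_B$ of
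\[
\sum_r(\gamma_r(a)-\gamma_r(b))+\sum_i(\tau_i(a)-\tau_i(b)).
\]
Fix a pair, and let $\ell=\|a-b\|$. We bound its term by a nonnegative variable that does not depend on the maximizers and has mean $O(c\log\lambda)\ell$.

Classify the scales as follows.
\begin{itemize}
\item A scale $r$ is \emph{short} if $r<2\ell/\theta$.
\item It is \emph{$i$-calm} if it is not short, $\rho_i(a)\le\theta r/2$, and $\rho_{i+1}(a)\ge11\theta\lambda r$.
\item It is \emph{busy} if it is neither short nor calm for any $i$.
\end{itemize}
This classification is independent of the hashes. The $i$-calm scales form an interval. At an $i$-calm scale, \eqref{eq:psi} gives $\omega_{i,r}=1$ at both $a$ and $b$. So $\chi_r$ and the other $\omega_{j,r}$ vanish at both points.

For a busy scale, take the largest $i$ with $\rho_i(a)\le\theta r/2$. It exists and is less than $c$, because $\rho_0(a)=0$ and $\rho_c=\infty$. Then $\theta r/2<\rho_{i+1}(a)<11\theta\lambda r$. Hence there are $O(c\log\lambda)$ busy scales. By \eqref{eq:mean},
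\[
Y=\sum_{r\text{ short or busy}}m_r(a,b)\qquad\text{satisfies}\qquad\E Y=O(c\log\lambda)\ell,
\]
where the short scales contribute a geometric sum $O(\ell)$.

At each scale, at most two of the functions $\omega_{i,r}$ are nonzero on $\{a,b\}$. By \eqref{eq:omegalip}, $|\gamma_r(a)-\gamma_r(b)|=O(m_r(a,b))$. This difference is zero at calm scales, so the terms $\gamma_r$ contribute $O(Y)$.

Next consider the indices $i$ for which $a$ and $b$ share an $i$-region. By \autoref{lem:approx}(iii), (iv) and \eqref{eq:omegalip}, their short and busy scales contribute $O(Y)$ in total. If the $i$-calm scales are $r_1,\dots,r_2$, they contribute $g_{r_1}-g_{2r_2}$ to $\tau_i$ at both points. By \autoref{lem:approx}(ii), the resulting difference is at most
\[
2\ell+40r_1h_{r_1}(a,b)+80r_2h_{2r_2}(a,b).
\]
This has mean $O(\ell)$ for each of the $c$ indices.

Finally, suppose one of the two points, say $a$, lies in an $i$-region of scale $R$ that does not contain the other. By \eqref{eq:inregion} and \autoref{lem:approx}, $|\tau_i(a)|\le14R/\lambda$, and $\tau_i(a)=0$ unless $R\ge\lambda/4$. Some $R'\ge R$ has $h_{R'}(a,b)\ge1/D$. So whenever $a$ and $b$ do not share an $i$-region,
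\[
|\tau_i(a)|+|\tau_i(b)|\le\frac{28D}{\lambda}\sum_{R'\ge\lambda/4}R'h_{R'}(a,b).
\]
The sum has $L$ terms and $\lambda\ge DL$, so the right side has mean at most $28\ell$. Adding these bounds over all indices and all pairs gives $\Gamma$.
\end{proof}

\lemregions*
\begin{proof}
Assume $\xi\ne0$; otherwise $W_i=0$. For a cell $Q$ of scale $r\le R_0$ that meets $S$, the function $t^f_{i,r}$ is constant on $Q$. Alice can compute its value $t^f(Q)$ from the label. Put
\[
u^f(Q)=\mathrm{sign}(\xi(Q))\,t^f(Q)/r\in[-7,7].
\]
Let $\mathcal D$ be the distribution $|\xi|/\|\xi\|_1$. For an $i$-region $P$, let $\mathcal D_P$ be $\mathcal D$ conditioned on the subtree of $P$, and put $M(P)=\max_f\E_{Q\sim\mathcal D_P}u^f(Q)$. By \eqref{eq:inregion}, $W_i/\|\xi\|_1$ is the mean of $M(P)$ when we draw $Q\sim\mathcal D$ and let $P$ be the $i$-region whose subtree contains $Q$. A cell in no such subtree contributes zero.

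We claim that few functions $u^f$ are distinct on the subtree of a given $P$. Let $R$ be the scale of $P$, and fix $v_0\in S\cap P$. By \eqref{eq:psi}, $\rho_{i+1}(v_0)>\theta R$. Only cells of scale $r\le R/\lambda$ have $t^f(Q)\ne0$. By \eqref{eq:close}, their values involve $f$ only at points of $Z_i$ within distance $2r+\theta R/4<\theta R$ of $v_0$. By (G2), there are at most $\beta$ such points. So there are at most $(d+1)^\beta$ distinct functions.

The parties draw $O(\epsilon^{-2}\log c)$ cells from $\mathcal D$. For each one, Alice announces its region $P$, if there is one. They then draw $O(\epsilon^{-2}(\beta\log(d+1)+\log(c/\epsilon)))$ cells from $\mathcal D_P$. This is possible by \autoref{fact:sample}, since each party can restrict its own share of the integer vector $4\xi$ to the subtree of $P$. They exchange counts to learn the signs, and Alice maximizes the empirical mean of $u^f$ over $f\in\cF$.

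By Hoeffding's inequality and a union bound, with probability at least $1-1/(200c)$, every such maximum is within $\epsilon/4$ of $M(P)$ and the overall average is within $\epsilon/2$ of $W_i/\|\xi\|_1$. Alice multiplies this average by a $(1\pm\epsilon/20)$ estimate of $\|\xi\|_1$, obtained with failure probability $1/(200c)$. Labels have $\poly(\lambda)$ bits, so the communication is as claimed.
\end{proof}

\coroutliers*
\begin{proof}
For $\tau=1,2,4,\dots$, let $E_\tau$ be the earth mover's distance under the metric $\min(\|u-v\|,\tau)$. For $\tau\le2d$, take $O(d^2)$ hash bits of scale $\tau$. By \eqref{eq:hash}, a Chernoff bound, and a union bound over pairs in $\{0,1\}^d$, some choice of these bits embeds this metric into a Hamming cube with constant distortion. Apply \autoref{thm:main} to each such $\tau$, and amplify by taking medians. We obtain, simultaneously for all these $\tau$, estimates
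\[
E_\tau\le\widehat E_\tau\le\alpha_0E_\tau,
\]
where $\alpha_0=O(c^2\log\log(nd\Delta))$ is an integer. For larger $\tau$ the metric no longer changes, so we reuse the last estimate.

Take the smallest $\tau$ with $\widehat E_\tau\le2\alpha_0k\tau$. An optimal matching for $E_\tau$ has at most $2\alpha_0k$ pairs at distance $\tau$ or more. Discarding them shows that $\EMD_{2\alpha_0k}\le\widehat E_\tau$. If $\tau=1$, it shows that $\EMD_{2\alpha_0k}=0$, and we output $0$.

Otherwise we output $\widehat E_\tau$. By the minimality of $\tau$,
\[
\alpha_0k\tau<\widehat E_{\tau/2}\le\alpha_0(\EMD_k+k\tau/2).
\]
So $k\tau<2\EMD_k$, and $\widehat E_\tau\le4\alpha_0\EMD_k$.
\end{proof}

\end{document}
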